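\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts,mathrsfs}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The ionization conjecture for molecules in Hartree-Fock and Kohn-Sham theory\thanks{{\it 2020 Mathematics Subject Classification}: 81V55, 35Q40, 35B45. {\it Key words}: Hartree-Fock, Kohn-Sham, a priori estimate, excess charge, capacity.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\sc Abstract}: We consider the mean-field system
\[
(P)\left\{\begin{array}{l}
\one(H<\eps)\leq\gamma\leq\one(H\leq\eps),\quad H=-\Delta+\phi+G'(\rho)-\theta K,\\[2pt]
-\Delta\phi=4\pi\big(\rho-\sum_{j=1}^Mz_j\delta_{R_j}\big)\ \text{ in }\R^3,
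\end{array}\right.
\]
where $\gamma$ is a fermionic density matrix with density $\rho$ and exchange operator $K$. It includes the Hartree-Fock model and the Kohn-Sham model in the local density approximation. Solovej [Ann. of Math., 158(2003), 509-576] proved that a Hartree-Fock atom of charge $Z$ binds at most $Z+C$ electrons. The corresponding bound for molecules, and in the Kohn-Sham model even for atoms, appears to have remained open. By a pointwise comparison of $\sqrt\rho$ with $\phi$, we obtain a priori estimates that do not depend on the number, the charges or the positions of the nuclei. We then prove that a ground state has at most $Z+C\kappa$ electrons, where $Z=\sum z_j$ and $\kappa$ is the Newtonian capacity of the union of the unit balls around the nuclei. The excess charge is therefore at most $CM$, and at most $C(1+R)$ if the nuclei lie in a ball of radius $R$. We also bound the Hartree-Fock ionization energy of all neutral molecules, and we solve $(P)$ for infinitely many nuclei without any periodicity.

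\section{Introduction}
This paper is about the number of electrons that $M$ fixed nuclei can bind in the system
\begin{equation}\label{P}
\left\{\begin{array}{l}
\one(H<\eps)\leq\gamma\leq\one(H\leq\eps),\quad H=-\Delta+\phi+G'(\rho)-\theta K,\\[2pt]
-\Delta\phi=4\pi(\rho-\mu)\ \text{ in }\R^3,\quad\lim\limits_{|x|\to\infty}\phi(x)=0.
\end{array}\right.
\end{equation}
The unknown $\gamma$ is an operator on $L^2(\R^3,\mathbb{C}^2)$, $\rho(x)=\operatorname{tr}\gamma(x,x)$ is its density, $K$ is the operator with kernel $\gamma(x,y)/|x-y|$, and $\eps\leq0$ is the Fermi level. The data satisfy
\begin{description}
\item $\rm(A_1)$ $\mu=\sum_{j=1}^Mz_j\delta_{R_j}$ with $M\geq1$, $z_j>0$ and distinct points $R_j\in\R^3$.
\item $\rm(A_2)$ $0\leq\theta\leq1$.
\item $\rm(A_3)$ $G\in C^1[0,\infty)$, $G(0)=0$ and $|G'(t)|\leq at^{1/3}$ for some $a\geq0$.
\end{description}
Problem (\ref{P}) is the Euler-Lagrange equation of
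\begin{equation}\label{I}
\begin{split}
I(\gamma)={}&\Tr(-\Delta\gamma)-\int(\mu*|x|^{-1})\rho\,dx+\int G(\rho)\,dx\\
&+\frac12\iint\frac{\rho(x)\rho(y)-\theta|\gamma(x,y)|^2}{|x-y|}\,dxdy .
\end{split}
\end{equation}
For $\theta=1$ and $G=0$ this is the Hartree-Fock model, and for $\theta=0$ and $G=0$ the reduced Hartree-Fock model. For $\theta=0$ and $G(t)=-ct^{4/3}$, possibly with a correlation term added, it is the Kohn-Sham model in the local density approximation. The case $0<\theta<1$ gives hybrid models.

Write $N=\Tr\gamma$ and $Z=\sum z_j$. The ionization conjecture states that a ground state can exist only if
\begin{equation}\label{conj}
N\leq Z+CM
\end{equation}
with a universal constant $C$; see the survey \cite{Nam}. Lieb \cite{L84} proved $N<2Z+M$ in the Schr\"odinger and Hartree-Fock theories. Benguria and Lieb \cite{BL} proved (\ref{conj}) in Thomas-Fermi-von Weizs\"acker (TFW) theory. For $M=1$, the conjecture was proved by Solovej in the reduced Hartree-Fock model \cite{S91} and in the Hartree-Fock model \cite{S03}, and by Frank, Nam and Van Den Bosch in the Thomas-Fermi-Dirac-von Weizs\"acker and M\"uller models \cite{FNV1,FNV2}. Goto \cite{Go} treated reduced Hartree-Fock molecules, under restrictions on the nuclei and with a constant depending on $M$. We know of no proof of (\ref{conj}) for general Hartree-Fock molecules, and of none for Kohn-Sham atoms. For the linear many-body Schr\"odinger operator we recall a 2026 announcement by OpenAI of a bound of the form (\ref{conj}). We have not been able to consult it and use nothing from it; a bound for that operator does not apply to the minimizers of (\ref{I}).

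A related question is whether (\ref{P}) has a solution with a bounded potential when there are infinitely many nuclei. This is known in TFW theory \cite{CLL98}. For Hartree-Fock type models, periodic crystals were studied in \cite{CLL01}. For disordered crystals, the reduced Hartree-Fock equation was obtained in \cite{CaLaLe} with the Yukawa interaction, but not with the Coulomb interaction.

The proofs in \cite{S03,FNV1,FNV2} compare the ground state with Thomas-Fermi theory, by an iteration over the distance to the nucleus. This is hard to carry out uniformly when many nuclei cluster at many scales. We start instead from an idea of Jiang and Zhou \cite[Lemma 3.1]{JZ}. For the system $-\Delta u+Vu+\lambda\phi u=|u|^{p-1}u$, $-\Delta\phi=u^2$ with $1<p<2$, they add a multiple of the Poisson equation to the Schr\"odinger equation and obtain $|u|\leq c\phi$. This controls the focusing term and gives an $L^\infty$ bound independent of the domain, so that they can pass from balls to $\R^3$. Related combinations of the two equations were used earlier in TFW theory \cite{BL,S90}.

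In our problem $u=\sqrt\rho$ is a subsolution of a similar equation, with exchange as the focusing term. The nuclei make $\phi$ negative, so we compare $u$ with $-\phi$. Let $S$ be the least constant such that $u\leq S+\eps-\phi$. This inequality is just strong enough to control the exchange on the scale of the local wavelength, and the Pauli principle then improves it to $\rho\leq C(S+1+\eps-\phi)^{3/2}$. With this in hand, adding the two equations shows that $S$ is bounded by a universal constant. Finally, we count the outer electrons by cutting and averaging as in \cite{FNV1}, combined with the triangle inequality argument of \cite{L84}, which we apply to an equilibrium measure.

{\bf Notations:} $B_r(x)$ is an open ball, $B_r=B_r(0)$, $|\cdot|_q$ is the norm of $L^q(\R^3)$, and $|\gamma(x,y)|$ is the Hilbert-Schmidt norm of a $2\times2$ matrix. We put
\[
\mathscr K=\{\gamma:0\leq\gamma\leq1,\ \Tr(1-\Delta)\gamma<\infty\},\quad E(N)=\inf\{I(\gamma):\gamma\in\mathscr K,\ \Tr\gamma=N\},
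\]
and $I_0$ is the functional (\ref{I}) with $\mu=0$. Further,
\[
d(x)=\min_j|x-R_j|,\qquad\Omega=\{x:d(x)\leq1\},\qquad\kappa=\operatorname{cap}\Omega,
\]
where the Newtonian capacity is normalized by $\operatorname{cap}\bar B_r=r$. Except in Theorem \ref{T3} and its proof, $C,c,C_i,c_i$ are positive constants that depend only on $a$.

\begin{definition}
A solution of (\ref{P}) is a pair $(\gamma,\eps)$ with $0\neq\gamma\in\mathscr K$ and $\eps\leq0$ that satisfies (\ref{P}). A ground state with $N$ electrons is a minimizer for $E(N)$, where $N>0$.
\end{definition}
In the Hartree-Fock model, a minimizer among Slater determinants is a ground state in this sense, by Lieb's variational principle \cite{L81}. In the Kohn-Sham model our definition allows fractional occupation numbers, as in \cite{AC}. The results are as follows.

\begin{theorem}\label{T1}
Let $\rm(A_1)$ to $\rm(A_3)$ hold. If there is a ground state with $N$ electrons, then
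\[
N\leq Z+C\kappa .
\]
In particular $N\leq Z+CM$, and $N\leq Z+C(1+R)$ if all the nuclei lie in a ball of radius $R$.
\end{theorem}

\begin{remark}
The first consequence is the conjecture (\ref{conj}). The second is stronger for compact clusters. For example, a piece of solid with $M$ nuclei and diameter $O(M^{1/3})$ carries an excess charge of at most $O(M^{1/3})$. We do not prove a matching lower bound, and we do not compute $C$.
\end{remark}

Theorem \ref{T1} rests on the following estimates, which do not require minimality.

\begin{theorem}\label{T2}
Let $\rm(A_1)$ to $\rm(A_3)$ hold. Every solution of (\ref{P}) with $N\geq Z$ satisfies
\[
-C\leq\eps\leq0,\qquad-C(1+d^{-4})\leq\phi\leq C,\qquad\rho\leq C(1+d^{-6}).
\]
In the Hartree-Fock model, if $N\geq Z$ and a Slater determinant minimizes $E(N)$, then $0\leq E(N-1)-E(N)\leq C$.
\end{theorem}

Since these bounds do not depend on $M$, we may let $M\to\infty$.

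\begin{theorem}\label{T3}
Let $\rm(A_2)$ and $\rm(A_3)$ hold, and let $\mu=\sum_{j=1}^\infty z_j\delta_{R_j}$ with $0<z_j\leq z_*$ and $|R_i-R_j|\geq r_*>0$ for $i\neq j$. For large $k$, let $(\gamma_k,\eps_k)$ be a solution of (\ref{P}) for the nuclei in $B_k$, with $\Tr\gamma_k\geq\mu(B_k)$ and potential $\phi_k$. Along a subsequence, $\gamma_k(x,y)\to\gamma(x,y)$ locally uniformly, $\phi_k\to\phi$ in $L^2_{loc}$ and $\eps_k\to\eps$. The limit satisfies (\ref{P}), with the condition at infinity replaced by
\[
\rho\leq C,\qquad|\phi|\leq C(1+d^{-1}),
\]
where $C$ depends only on $a,z_*,r_*$.
\end{theorem}

\begin{remark}
Such $\gamma_k$ exist in the Hartree-Fock model, since $E(N)$ is attained for every integer $N<Z+1$ \cite{LS}. They also exist for $\theta=0$, $G(t)=-ct^{4/3}$ and integer charges, since $E(Z)$ is then attained \cite{AC}. Testing the Poisson equation shows that the limit is screened: for $\chi\in C_0^\infty(\R^3)$ and $L\geq1$, we have $|\int\chi(x/L)\,d(\rho-\mu)|\leq C_\chi L$. Uniqueness of the limit is not claimed.
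\end{remark}

\section{Ground states and solutions of (\ref{P})}
This section collects the basic properties of (\ref{P}). For $\gamma\in\mathscr K$ we have $\sqrt\rho\in H^1$, and so $\rho\in L^1\cap L^3$. Hence $\rho*|x|^{-1}$ is continuous and vanishes at infinity, and $G'(\rho)\in L^3$. By Hardy's inequality, $K$ is a Hilbert-Schmidt operator. Thus $H$ is self-adjoint on $H^2$ and bounded below, and its graph norm is equivalent to the $H^2$ norm.

\begin{lemma}\label{L21}
{\bf(i)} If $\gamma_0,\gamma_1\in\mathscr K$ and $\Tr\gamma_0+\Tr\gamma_1\leq N$, then $E(N)\leq I(\gamma_0)+I_0(\gamma_1)$.

{\bf(ii)} A ground state solves (\ref{P}) for some $\eps\leq0$.
\end{lemma}
{\it Proof.} Both facts are standard. {\bf(i)} After a cut-off we may assume that the kernels of $\gamma_0$ and $\gamma_1$ have compact support. Take a compactly supported $\gamma_2\in\mathscr K$ that carries the missing trace, and dilate it until $I_0(\gamma_2)$ is as small as we wish. Now translate $\gamma_1$ and $\gamma_2$ to infinity in different directions. The sum of the three operators is in $\mathscr K$ and has trace $N$, and its energy tends to $I(\gamma_0)+I_0(\gamma_1)+I_0(\gamma_2)$.

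{\bf(ii)} By (i), a ground state minimizes $I$ on the convex set $\{\gamma'\in\mathscr K:\Tr\gamma'\leq N\}$. It therefore minimizes $\gamma'\mapsto\Tr H\gamma'$ on this set, and the bathtub principle gives (\ref{P}). $\Box$

\medskip
Let $(\gamma,\eps)$ be a solution. Then $\one(H<\eps)$ has finite rank, and $\gamma-\one(H<\eps)$ is a trace class operator on $\ker(H-\eps)$. So
\[
\gamma=\sum_in_i|u_i\rangle\langle u_i|,\qquad Hu_i=\eps_iu_i,\quad\eps_i\leq\eps,\quad0<n_i\leq1,\quad\sum_in_i=N,
\]
with orthonormal $u_i$. The $\eps_i$ take finitely many values, and so the $u_i$ are bounded in $H^2$. In particular, $\rho=\sum n_i|u_i|^2$ is continuous and vanishes at infinity. We put
\[
u=\sqrt\rho,\qquad X_k(x)=\int\frac{|\gamma(x,y)|^2}{|x-y|^k}\,dy\quad(k=1,2),\qquad\sigma=X_1/\rho,
\]
with $\sigma=0$ where $\rho=0$.

\begin{lemma}\label{L22}
For $k=1,2$, $r>0$ and $\psi\in L^2$, we have
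\begin{gather}
X_k(x)\leq\rho(x)\Big(r^{-k}+\int_{B_r(x)}\frac{\rho(y)}{|x-y|^k}\,dy\Big),\label{X}\\
|K\psi|\leq X_2^{1/2}|\psi|_2,\qquad|K\psi|_2\leq\int X_2^{1/2}|\psi|\,dx.\label{K}
\end{gather}
Moreover, in the sense of distributions,
\begin{equation}\label{sub}
\Delta u\geq(\phi-\eps-au^{2/3}-\sigma)u .
\end{equation}
\end{lemma}
{\it Proof.} We have $|\gamma(x,y)|^2\leq\rho(x)\rho(y)$ and
\begin{equation}\label{hole}
\int|\gamma(x,y)|^2dy=\sum_in_i^2|u_i(x)|^2\leq\rho(x).
\end{equation}
Using the first bound in $B_r(x)$ and the second outside gives (\ref{X}). The inequalities (\ref{K}) follow from those of Cauchy-Schwarz and Minkowski. The $\ell^2$-valued function $U=(\sqrt{n_i}u_i)_i$ is in $H^2$, $|U|=u$, and
\[
\operatorname{Re}\langle U,\Delta U\rangle=\sum_in_i(\phi+G'(\rho)-\eps_i)|u_i|^2-\theta X_1\geq(\phi-\eps-au^{2/3}-\sigma)u^2 .
\]
As in \cite{HO}, Kato's inequality now gives (\ref{sub}). $\Box$

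\section{Pointwise a priori estimates for solutions of problem (\ref{P})}
Fix a solution $(\gamma,\eps)$, and define
\[
S=\sup_{\R^3}(u+\phi-\eps),\qquad Y=S+1+\eps-\phi .
\]
The number $S$ is finite, and $S\geq-\eps\geq0$ by letting $|x|\to\infty$. The function $Y$ is continuous away from the nuclei and tends to $+\infty$ at each of them. It satisfies
\begin{equation}\label{Y}
Y\geq1+u,\qquad\Delta Y=4\pi(\rho-\mu).
\end{equation}
Lemma \ref{L33} improves the comparison $\rho\leq Y^2$ to $\rho\leq CY^{3/2}$. Lemmas \ref{L34} and \ref{L35} then bound $S$ and $Y$. We write
\[
[f]_{q,x,r}=\Big(r^{-3}\int_{B_{2r}(x)}|f|^q\Big)^{1/q}.
\]
The first step is a weak Harnack inequality for supersolutions of the Thomas-Fermi equation. Its proof is given in the Appendix.

\begin{lemma}\label{L31}
There are absolute constants $\delta_0\in(0,1)$ and $C_0>0$ with the following property. Let $A>0$, and let $0\leq f\in L^{3/2}_{loc}(\R^3)$ satisfy $-\Delta f+Af^{3/2}\geq0$ in the sense of distributions. If $f$ is continuous and positive at $x_1$, then
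\[
[f]_{5/2,x_1,r}\leq C_0f(x_1)\quad\text{for }r=\delta_0\big(A^2f(x_1)\big)^{-1/4}.
\]
\end{lemma}

The Pauli principle $\gamma\leq1$ enters through the next lemma.

\begin{lemma}\label{L32}
Let $0<r\leq1$, $[Y]_{5/2,x_1,r}\leq Lr^{-2}$ and $[\rho]_{5/3,x_1,r}\leq Lr^{-4}$. Then $\rho(x_1)\leq C(a,L)r^{-3}$.
\end{lemma}
{\it Proof.} Assume $\rho(x_1)>0$, and choose a spin component $s$ such that $\rho_s:=\sum n_i|u_{i,s}(x_1)|^2\geq\rho(x_1)/2$. We use the familiar device of adding one variable. Let
\[
\psi(x,t)=\sum_i\alpha_i\cos\big(t\sqrt{\eps-\eps_i}\big)u_i(x),\qquad\alpha_i=n_i\overline{u_{i,s}(x_1)}\,\rho_s^{-1/2}.
\]
Since $\sum|\alpha_i|<\infty$, the function $\psi$ is continuous and belongs to $H^2_{loc}(\R^4)$. Since $n_i\leq1$, we have $\sum|\alpha_i|^2\leq1$. Thus
\[
|\psi(\cdot,t)|_2\leq1,\qquad|\psi(x_1,0)|^2\geq\rho(x_1)/2,\qquad\partial_t^2\psi=(H-\eps)\psi .
\]
By (\ref{Y}), $\eps-\phi-G'(\rho)\leq Y+au^{2/3}\leq(1+a)Y$. So Kato's inequality and (\ref{K}) show that $v(x,t)=r^{3/2}|\psi(x_1+rx,rt)|$ satisfies
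\begin{equation}\label{v}
-\Delta_{x,t}v\leq(1+a)r^2Y(x_1+rx)\,v+F(x),\qquad F(x)=r^{7/2}X_2(x_1+rx)^{1/2},
\end{equation}
and $|v(\cdot,t)|_2\leq1$.

Let $\tilde\rho(x)=r^4\rho(x_1+rx)\one_{B_2}(x)$, so that $|\tilde\rho|_{5/3}\leq L$. By (\ref{X}) and $r\leq1$,
\[
F^2\leq\tilde\rho\,(1+\tilde\rho*|x|^{-2})\quad\text{in }B_1 .
\]
The Hardy-Littlewood-Sobolev inequality bounds $\tilde\rho*|x|^{-2}$ in $L^{15/4}$. Hence $F$ is bounded in $L^{30/13}(B_1)$, and so is the coefficient of $v$ in (\ref{v}).

We now use the local maximum principle \cite[Theorem 4.1]{HL}: if $0\leq v\in H^1$ and $-\Delta v\leq bv+F$ in the unit ball of $\R^n$, with $b,F\in L^q$ and $q>n/2$, then $v\leq C(n,q,\|b\|_{L^q})(\|v\|_{L^2}+\|F\|_{L^q})$ in the concentric ball of radius $1/2$. Here $n=4$ and $q=30/13>2$. Thus $v(0,0)\leq C(a,L)$, which is the claim. $\Box$

\begin{lemma}\label{L33}
We have $\rho\leq C_1Y^{3/2}$ and $\sigma\leq CY$.
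\end{lemma}
{\it Proof.} The function $\rho Y^{-3/2}$ is continuous and vanishes at the nuclei and at infinity. So it attains its maximum $\Lambda>0$ at a point $x_1$ that is not a nucleus. Let $m=Y(x_1)\geq1$. By (\ref{Y}), $\Lambda m^{3/2}=\rho(x_1)\leq m^2$. Therefore
\[
\rho\leq m^{1/2}Y^{3/2}\quad\text{and}\quad-\Delta Y+4\pi m^{1/2}Y^{3/2}\geq0\quad\text{in }\R^3 .
\]
Apply Lemma \ref{L31} with $A=4\pi m^{1/2}$. Then $r=\delta_0(4\pi m)^{-1/2}\leq1$, and
\[
[Y]_{5/2,x_1,r}\leq C_0m\leq Cr^{-2},\qquad[\rho]_{5/3,x_1,r}\leq m^{1/2}(C_0m)^{3/2}\leq Cr^{-4}.
\]
Lemma \ref{L32} gives $\rho(x_1)\leq C_1m^{3/2}$, that is, $\Lambda\leq C_1$.

Now let $x$ be any point that is not a nucleus, and let $m=Y(x)$. Lemma \ref{L31} with $A=4\pi C_1$ gives $[\rho]_{5/3,x,r}\leq Cm^{3/2}$ for $r=cm^{-1/4}$. By (\ref{X}) and H\"older's inequality, $\sigma(x)\leq r^{-1}+Cr^2m^{3/2}\leq Cm$. $\Box$

\medskip
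We can now add the two equations, in the manner of \cite{JZ}.

\begin{lemma}\label{L34}
If $N\geq Z$, then $S\leq C_2$.
\end{lemma}
{\it Proof.} Let
\[
w=u+\phi-\eps-S+1=2+u-Y,\qquad O=\{w>0\}.
\]
Then $\sup w=1$. On the open set $O$, Lemma \ref{L33} gives $Y<2+CY^{3/4}$. So $Y$, $u$ and $\sigma$ are bounded by $C$ on $O$, and $\bar O$ contains no nucleus. Adding the Poisson equation to (\ref{sub}) and using $\phi-\eps=S+1-Y$, we find
\[
\Delta w\geq(S+1-Y-au^{2/3}-\sigma-4\pi u)u\geq(S-C_2)u\quad\text{in }O .
\]

Suppose that $S>C_2$. Then $w^+$ is continuous and subharmonic in $\R^3$, and it tends to $(1-\eps-S)^+$ at infinity. Since $\sup w^+=1$, the maximum principle gives $S\leq-\eps$. Hence $S=-\eps$ and $w=1+u+\phi$.

The function $1-w^+$ is nonnegative and superharmonic, and it equals $1$ near $R_1$. So there is $\eta>0$ such that, for large $|x|$,
\[
-\phi(x)\geq-\phi(x)-u(x)=1-w^+(x)\geq\eta/|x| .
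\]
On the other hand, by Newton's theorem, the mean of $|x|\phi$ over the sphere $|x|=r$ tends to $N-Z$ as $r\to\infty$. Thus $N-Z\leq-\eta<0$, a contradiction. $\Box$

\medskip
So far we have used only that the occupied levels lie below $\eps$. The next lemma uses that all the levels below $\eps$ are filled. It is an estimate of Keller-Osserman type, with the Sommerfeld exponent.

\begin{lemma}\label{L35}
If $N\geq Z$, then $Y\leq C(1+d^{-4})$.
\end{lemma}
{\it Proof.} Fix $x_0$ with $d(x_0)>0$, and let $D=\frac12\min\{1,d(x_0)\}$. Let $T$ be the maximum of $(D-|x-x_0|)^4Y(x)$ over $\bar B_D(x_0)$, attained at $x_1$, and let $m=Y(x_1)$. Since $D^4Y(x_0)\leq T$, it suffices to bound $T$. Suppose that $T$ is large. Then $m\geq T$ is also large.

Put $s_0=m^{-1/4}$. Since $D-|x_1-x_0|=T^{1/4}s_0$, the ball $B_{2s_0}(x_1)$ lies in $B_D(x_0)$. In this ball,
\begin{equation}\label{top}
Y\leq(1-2T^{-1/4})^{-4}m\leq2m,\qquad0\leq\Delta Y=4\pi\rho\leq Cm^{3/2}.
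\end{equation}
The interior gradient estimate gives $|\nabla Y|\leq Cm/s_0$ in $B_{s_0}(x_1)$. So there is $c_1\in(0,1)$ such that
\[
|Y-m|\leq m/8\quad\text{in }B_s(x_1),\qquad s=c_1s_0 .
\]

Let $B\subset B_{s/2}(x_1)$ be a ball of radius $b=\beta m^{-1/2}$. Let $\psi\in C_0^\infty(B)$ be a translated and dilated copy of a fixed function, with $|\psi|_2=1$. Fix the absolute constant $\beta$ so that $|\Delta\psi|_2\leq m/8$. For large $T$ we have $b\leq s/4$. By (\ref{X}) with $r=b$, we get $X_2\leq Cm^{5/2}$ in $B$. As $|\psi|_1\leq Cm^{-3/4}$, (\ref{K}) gives $|K\psi|_2\leq Cm^{1/2}$. Also $|G'(\rho)|\leq Cm^{1/2}$ in $B$. Since
\[
H-\eps+m=-\Delta+(m-Y)+S+1+G'(\rho)-\theta K,
\]
Lemma \ref{L34} yields $|(H-\eps+m)\psi|_2\leq m/4+Cm^{1/2}\leq m/2$. By the spectral theorem, $|\one(H\geq\eps)\psi|_2\leq1/2$. Hence
\[
\int_B\rho\,dx\geq\langle\psi,\gamma\psi\rangle\geq\langle\psi,\one(H<\eps)\psi\rangle\geq3/4 .
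\]

The ball $B_{s/2}(x_1)$ contains at least $c(s/b)^3$ disjoint balls of radius $b$. So the integral of $\rho$ over it is at least $cs^3m^{3/2}$. Therefore the mean of $Y$ over $\partial B_s(x_1)$ is
\[
m+\int_{B_s(x_1)}\Big(\frac1{|x-x_1|}-\frac1s\Big)\rho\,dx\geq m+cs^2m^{3/2}=(1+c_2)m .
\]
For large $T$ this contradicts (\ref{top}). $\Box$

\section{Proofs of Theorems \ref{T1} and \ref{T2}}
{\bf Proof of Theorem \ref{T2}:} The definitions of $S$ and $Y$ give $0\leq-\eps\leq S$ and $1-Y\leq\phi\leq S$. So the three estimates follow from Lemmas \ref{L33}, \ref{L34} and \ref{L35}.

Let $\gamma$ be a Hartree-Fock ground state that is a projection. We may take $\eps$ to be its highest occupied eigenvalue, with normalized eigenfunction $u_N$. The direct and exchange terms cancel on an operator of rank one. Hence
\[
E(N-1)\leq I(\gamma-|u_N\rangle\langle u_N|)=E(N)-\eps\leq E(N)+C .
\]
The inequality $E(N)\leq E(N-1)$ follows from Lemma \ref{L21}(i). $\Box$

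\medskip
For the rest of this section, $\gamma$ is a ground state with $N\geq Z$. By Lemma \ref{L21}(ii) and the results of Section 3,
\begin{equation}\label{out}
|\phi|+\rho+\sigma\leq C_3\quad\text{on }\{d\geq1\}.
\end{equation}
Let $\nu$ be the equilibrium measure of $\Omega$, and let $h=\nu*|x|^{-1}$ (see \cite{La}). Since $\Omega$ is a finite union of closed balls, $h$ is continuous and equals $1$ on $\Omega$. It is harmonic outside $\Omega$ and vanishes at infinity. Moreover $\nu(\Omega)=\kappa$ and $\int|\nabla h|^2=4\pi\kappa$. Comparison with a single ball gives $h\geq1/d$ outside $\Omega$. We put
\[
\ell=1/h,\qquad F_t=\{\ell\geq t\},\qquad N_t=\int_{F_t}\rho\,dx,\qquad g_\xi(x)=\frac{\ell(x)}{|x-\xi|}.
\]
For $x\in F_2$ we have $\operatorname{dist}(x,\Omega)=d(x)-1\geq\ell(x)/2$. Thus, for $x\in F_2$ and $\xi\in\Omega$,
\begin{equation}\label{g}
g_\xi(x)\leq2,\qquad\int g_\xi(x)\,d\nu(\xi)=1,\qquad|\nabla\ell(x)|\leq\int g_\xi(x)^2d\nu(\xi)\leq2 .
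\end{equation}
In particular, $\max\{\ell,2\}$ is Lipschitz with constant $2$. Theorem \ref{T1} requires two more lemmas.

\begin{lemma}\label{L41}
{\bf(i)} $N-Z\leq N_{20}+C\kappa$ and $N_2\leq N_{20}+C\kappa$.

{\bf(ii)} Let $\rho_e=\rho\one_{F_2}$ and $\phi_e=\rho_e*|x|^{-1}$. Then $\phi-\phi_e\geq-Ch$ outside $\Omega$.
\end{lemma}
{\it Proof.} {\bf(i)} Let $\zeta:[0,1]\to[0,1]$ be smooth, zero near $0$ and constant near $1$. Then $\zeta(h)\in C_0^\infty(\R^3)$, and by (\ref{out}),
\[
\Big|\int\zeta(h)\,d(\rho-\mu)\Big|=\frac1{4\pi}\Big|\int\phi\,\zeta''(h)|\nabla h|^2dx\Big|\leq C_3\kappa\max|\zeta''| .
\]
For the first inequality, take $\zeta=1$ on $[1/20,1]$. For the second, take $\zeta=1$ on $[1/20,1/2]$ and $\zeta=0$ near $1$.

{\bf(ii)} The function $\phi_e$ is continuous, vanishes at infinity and is harmonic outside $F_2$. So it attains its maximum $m$ at a point of $F_2$. The function $\phi-\phi_e+(C_3+m)h$ is superharmonic outside $\Omega$, is nonnegative on $\partial\Omega$ and vanishes at infinity. Hence it is nonnegative outside $\Omega$. At the maximum point of $\phi_e$ this gives $m\leq C_3+(C_3+m)/2$. So $m\leq3C_3$, and (ii) follows. $\Box$

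\begin{lemma}\label{L42}
We have
\[
\iint_{F_{20}\times F_{20}}\min\Big\{1,\frac{\ell(x)}{|x-x'|}\Big\}\rho(x)\rho(x')\,dxdx'\leq CN_2 .
\]
\end{lemma}
{\it Proof.} Let $r\geq2$ and $B_r(y)\subset F_2$, and put $\Sigma=B_r(y)\setminus B_{r-1}(y)$. Choose radial Lipschitz functions $\chi=\chi_{r,y}$ and $\chi_0$ with $\chi^2+\chi_0^2=1$, such that $\chi=1$ in $B_{r-1}(y)$, $\chi=0$ outside $B_r(y)$, and $|\nabla\chi|^2+|\nabla\chi_0|^2\leq C\one_\Sigma$. By Lemma \ref{L21}(i) and the IMS localization formula,
\begin{align*}
0\geq{}&I(\gamma)-I(\chi_0\gamma\chi_0)-I_0(\chi\gamma\chi)\\
={}&-\int(|\nabla\chi|^2+|\nabla\chi_0|^2)\rho+\int\big(G(\rho)-G(\chi^2\rho)-G(\chi_0^2\rho)\big)\\
&-\int(\mu*|x|^{-1})\chi^2\rho+\iint\chi^2(x)\chi_0^2(x')\frac{\rho(x)\rho(x')-\theta|\gamma(x,x')|^2}{|x-x'|}.
\end{align*}
The first two integrands vanish outside $\Sigma$, and they are bounded by $C\rho$ because of (\ref{out}). Also
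\[
(\chi_0^2\rho-\mu)*|x|^{-1}=\phi-\phi_e+(\chi_0^2\rho_e)*|x|^{-1}.
\]
So Lemma \ref{L41}(ii) gives
\begin{equation}\label{cut}
\begin{split}
\iint\chi^2(x)\chi_0^2(x')\frac{\rho(x)\rho_e(x')}{|x-x'|}\leq{}&C\int(h\chi^2+\one_\Sigma)\rho\\
&+\iint\chi^2(x)\chi_0^2(x')\frac{|\gamma(x,x')|^2}{|x-x'|}.
\end{split}
\end{equation}

For $r\in\{2,4,8,\dots\}$, let $A_r=\{8r\leq\ell\leq22r\}$. If $y\in A_r$, then $6r\leq\ell\leq24r$ in $B_r(y)$, so that (\ref{cut}) holds. We integrate (\ref{cut}) over $y\in A_r$ against $r^{-2}dy$ and sum over $r$. A given point $x$ lies in these balls for at most three values of $r$, all comparable to $\ell(x)$, and only if $x\in F_2$. So the first term on the right contributes at most $CN_2$. In the two double integrals, $\chi^2(x)\chi_0^2(x')$ is replaced by
\[
p(x,x')=\sum_rr^{-2}\int_{A_r}\chi_{r,y}^2(x)\big(1-\chi_{r,y}^2(x')\big)\,dy .
\]
This integrand vanishes unless $y\in B_r(x)\setminus B_{r-1}(x')$. Hence $p(x,x')\leq C(1+|x-x'|)\one_{F_2}(x)$. By (\ref{hole}) and (\ref{out}), the exchange term contributes at most $C\int_{F_2}(\sigma+1)\rho\leq CN_2$. We have proved
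\begin{equation}\label{p}
\iint p(x,x')\frac{\rho(x)\rho_e(x')}{|x-x'|}\,dxdx'\leq CN_2 .
\end{equation}

It remains to bound $p$ from below. Let $x\in F_{20}$ and $D=|x-x'|\geq4$, and choose the dyadic $r\geq2$ with $10r\leq\ell(x)<20r$. Then $B_r(x)\subset A_r$, and the integrand in $p$ equals $1$ for $y\in B_{r-1}(x)\setminus B_r(x')$. This set contains the points $y=x+te$ with
\[
|e|=1,\qquad e\cdot(x-x')\geq D/2,\qquad(r-D/2)^+<t<r-1,
\]
because $|y-x'|\geq t+D/2$ for them. Its volume is therefore at least $cr^2\min\{D,r\}$. Thus $p(x,x')\geq c\min\{D,\ell(x)\}$, and (\ref{p}) controls the pairs with $D\geq4$. By (\ref{out}), the pairs with $D<4$ contribute at most $CN_2$. $\Box$

\medskip
{\bf Proof of Theorem \ref{T1}:} We may assume $N\geq Z$. Let $x,x'\in F_{20}$. The triangle inequality $|x-x'|\leq|x-\xi|+|x'-\xi|$ gives
\[
|x-x'|\int g_\xi(x)g_\xi(x')\,d\nu(\xi)\leq\ell(x)\ell(x')\big(h(x)+h(x')\big)=\ell(x)+\ell(x').
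\]
By (\ref{g}), the same integral is also at most $2$. Hence
\[
\int g_\xi(x)g_\xi(x')\,d\nu(\xi)\leq2\min\Big\{1,\frac{\ell(x)}{|x-x'|}\Big\}+2\min\Big\{1,\frac{\ell(x')}{|x-x'|}\Big\}.
\]
Using (\ref{g}), the Cauchy-Schwarz inequality, and Lemmas \ref{L42} and \ref{L41}(i), we obtain
\begin{align*}
N_{20}^2=\Big(\int d\nu(\xi)\int_{F_{20}}g_\xi\rho\,dx\Big)^2&\leq\kappa\int\Big(\int_{F_{20}}g_\xi\rho\,dx\Big)^2d\nu(\xi)\\
&\leq C\kappa N_2\leq C\kappa(N_{20}+\kappa).
\end{align*}
So $N_{20}\leq C\kappa$, and Lemma \ref{L41}(i) gives $N-Z\leq C\kappa$. Finally, $\kappa\leq M$ because capacity is subadditive, and $\kappa\leq1+R$ because it is monotone. $\Box$

\section{Proof of Theorem \ref{T3}}
In this section the constants may also depend on $z_*$ and $r_*$. Objects attached to $\gamma_k$ carry the index $k$.

Let $b=\min\{1,r_*/3\}$. By Lemma \ref{L35}, $Y_k\leq C$ outside the balls $B_b(R_j)$ with $R_j\in B_k$. In each of these balls, $Y_k-z_j/|x-R_j|$ is subharmonic. Hence $Y_k\leq C(1+d^{-1})$ everywhere. By Lemma \ref{L33}, we may now apply Lemma \ref{L32} with $r=1$ at every point. Together with Lemma \ref{L34}, this gives
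\begin{equation}\label{unif}
|\eps_k|+\rho_k\leq C,\qquad|\phi_k|\leq C(1+d^{-1}).
\end{equation}

Next we bound $K_k$. Write $|x|^{-1}=e^{-|x|}|x|^{-1}+(1-e^{-|x|})|x|^{-1}$. The first part gives an operator of norm at most $C$ by Schur's test, since $|\gamma_k(x,y)|\leq C$. The second part is the Fourier transform of a probability measure. It gives an average of the operators $e^{i\xi\cdot x}\gamma_ke^{-i\xi\cdot x}$, which has norm at most $1$. So $\|K_k\|\leq C$.

The function $d^{-1}$ is uniformly locally square integrable, and hence it is $\Delta$-bounded with relative bound zero \cite[Theorem XIII.96]{RS}. It follows that $H_k\geq-C$, and that the graph norm of $H_k$ is equivalent to the $H^2$ norm uniformly in $k$. The range of $\gamma_k$ lies in the spectral subspace of $H_k$ for $[-C,0]$. So the operators $T_k=(1-\Delta)\gamma_k(1-\Delta)$ are uniformly bounded.

Along a subsequence, $\eps_k\to\eps$ and $T_k$ converges weakly. The kernel of $(1-\Delta)^{-1}$, as a function of one variable, is in $L^2$ and depends continuously on the other variable in that norm. Therefore $\gamma_k$ converges weakly to some $\gamma$ with $0\leq\gamma\leq1$, and the kernels converge locally uniformly. In particular $\rho_k\to\rho$ locally uniformly. By (\ref{unif}) and interior estimates for the Poisson equation, we may also assume that $\phi_k\to\phi$ in $L^2_{loc}$. The limit satisfies $-\Delta\phi=4\pi(\rho-\mu)$ and the bounds (\ref{unif}). As above, $K$ is bounded and $H$ is self-adjoint on $H^2$.

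Let $\psi\in C_0^\infty$. Then $K_k\psi\to K\psi$ locally uniformly. By (\ref{hole}) and Minkowski's inequality, the $L^2$ norm of $K_k\psi$ outside $B_R$ is at most $C_\psi/R$ for large $R$. So $H_k\psi\to H\psi$ in $L^2$. Since $C_0^\infty$ is a common core, $f(H_k-\eps_k)\to f(H-\eps)$ strongly for every bounded continuous $f$ \cite[Theorems VIII.20 and VIII.25]{RS}.

Take bounded continuous functions $f_-\leq\one_{(-\infty,0)}$ and $f_+\geq\one_{(-\infty,0]}$. Passing to the limit in $f_-(H_k-\eps_k)\leq\gamma_k\leq f_+(H_k-\eps_k)$ gives
\[
f_-(H-\eps)\leq\gamma\leq f_+(H-\eps).
\]
Letting $f_\pm$ converge monotonically to the two indicator functions, we obtain the first line of (\ref{P}). $\Box$

\section{Appendix}
{\bf Proof of Lemma \ref{L31}:} Let $y(x)=A^2(8r)^4f(x_1+8rx)$. Then $\omega=-\Delta y+y^{3/2}$ is a nonnegative measure, and $y(0)=(8\delta_0)^4$. It suffices to show that, for a small absolute constant $\delta_0$, the norm of $y$ in $L^{5/2}(B_{1/4})$ is bounded by an absolute constant.

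We first bound $\omega(B_{1/2})$. Suppose that $\omega(B_{1/2})\geq m>0$, and let $\omega'\leq\omega$ be a nonnegative measure of mass $m$ carried by $B_{1/2}$. With $\Gamma$ the Green operator of $-\Delta$ in $B_1$, put
\[
v_1=\Gamma\omega',\qquad v_2=\Gamma(v_1^{3/2}),\qquad v=v_1-v_2 .
\]
Then $\Delta(v-y)\geq v_1^{3/2}-y^{3/2}$, and the right side is nonnegative where $v>y$. By Kato's inequality, $(v-y)^+$ is subharmonic in $B_1$. It is at most $v_1$, which tends to zero at $\partial B_1$. Hence $v\leq y$ almost everywhere.

The Green function is bounded below on $B_{1/2}\times B_{1/2}$, so $v_1\geq cm$ in $B_{1/2}$. By Jensen's inequality,
\[
v_2(x)\leq Cm^{1/2}\int\!\!\int_{B_1}\frac{dx'}{|x-x'|\,|x'-\xi|^{3/2}}\,d\omega'(\xi)\leq Cm^{3/2}.
\]
Since $y$ is continuous at $0$, we get $y(0)\geq cm-Cm^{3/2}$. Fix $m=m_0$ so that the right side is positive, and then fix $\delta_0$ so that $(8\delta_0)^4$ is smaller than it. This is a contradiction, and so $\omega(B_{1/2})<m_0$.

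Now take $\eta\in C_0^\infty(B_{1/2})$ with $0\leq\eta\leq1$ and $\eta=1$ on $B_{1/3}$. Since $|\Delta\eta^6|\leq C\eta^4$, H\"older's inequality gives
\[
\int\eta^6y^{3/2}dx=\int\eta^6d\omega+\int y\,\Delta\eta^6dx\leq m_0+C\Big(\int\eta^6y^{3/2}dx\Big)^{2/3}.
\]
Thus $\int_{B_{1/3}}y^{3/2}\leq C$, and the measure $\Delta y$ has total variation at most $C$ in $B_{1/3}$. The Newtonian potential of this measure is bounded in $L^{5/2}(B_{1/3})$, because $5/2<3$. It differs from $y$ by a harmonic function that is bounded in $L^1(B_{1/3})$, and hence in $L^\infty(B_{1/4})$. $\Box$

\end{document}
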